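\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm0}{Theorem}
\newtheorem{cor0}[thm0]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

\newcommand{\Oc}{\mathcal O}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Hc}{\mathcal H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\title[Ranks and the motion of singular fibers]{Mordell--Weil ranks, Alexander polynomials and the motion of singular fibers}
\author{Claude}
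\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a one-parameter family of non-isotrivial elliptic surfaces over $\PP^1$ of height $n$ and rank $r$, all singular fibers move according to one first order differential equation of degree $O(n/r)$. The same method bounds the Mordell--Weil rank of an elliptic threefold over $\PP^2$, and the multiplicities of the roots of the Alexander polynomial of a plane curve, in terms of the class or the genus of a single component of the discriminant or of the curve. The singularities are arbitrary. The bounds are independent of the degree as soon as the genus or the number of cusps is a fixed proportion of its square. For Alexander polynomials they are sharp up to an absolute constant.
\end{abstract}

\maketitle

\section*{Introduction}

Pencils are the standard source both of irregular cyclic covers of the plane and of families of elliptic surfaces with many sections. If a plane curve is the union of $q$ members of the pencil spanned by $F$ and $G$, then its Alexander polynomial has roots of multiplicity at least $q-2$. Such a curve is tangent to the form $F\,dG-G\,dF$, whose degree is about $q$ times smaller than that of the curve. Likewise, let an elliptic curve over $\CC(u)$ be pulled back by a rational function $u=\varphi(s,t)$, where $s$ is a parameter. The sections survive, and the positions $t(s)$ of all the singular fibers satisfy $\varphi_t\,t'+\varphi_s=0$.

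One would like to know whether a large rank, or a large irregularity, can arise in any other way. It is not known whether ranks over $\CC(t)$ are bounded \cite[Question~14.3]{SS}. The general upper bound for height $n$ is $10n-2$ (cf.~\cite{Cox}), and Shioda's example of rank $68$ was only recently surpassed by one of rank $76$~\cite{R76}. Over $\PP^2$, ranks and Alexander polynomials have been studied through the local types of the singularities \cite{Li,HK,CL}. For curves with nodes and cusps, Cogolludo-Agust\'in and Libgober \cite{CL} identified the degree of the Alexander polynomial with a Mordell--Weil rank and bounded it linearly in the degree of the curve. Kloosterman \cite{Kl} improved the slope of this bound.

Here we show that the differential equation of low degree, which in the examples above comes from the pencil, is always present. Let $\Bbbk$ be an algebraic closure of $\CC(s)$, with derivation ${}'=d/ds$. The \emph{height} of an elliptic curve over $\Bbbk(t)$ is the least $n$ for which it has an equation $y^2=x^3+A(t)x+B(t)$ with $\deg A\le 4n$ and $\deg B\le 6n$.

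\begin{thm0}\label{motion}
Let $E$ be an elliptic curve over $\Bbbk(t)$ of height $n$ and rank $r\ge1$, with $j(E)\notin\Bbbk$. There is a non-zero polynomial $Q\in\Bbbk[t,v]$ with
$$
\deg_vQ\le 23,\qquad \deg_tQ\le 10^7\,\frac nr,
$$
such that $Q(t_i,t_i')=0$ for every place $t_i\in\Bbbk$ of bad reduction.
\end{thm0}

In the plane, tangency to a differential of low degree restricts the numerical invariants of a curve. For an irreducible plane curve $C$ we write $g(C)$ for the geometric genus and $\deg C^*$ for the class, which is zero for a line. An elliptic curve over $\CC(\PP^2)$ has \emph{height} $n$ if the coefficients of its minimal Weierstrass equation are forms of degrees $4n$ and $6n$.

\begin{thm0}\label{threefold}
Let $E$ be an elliptic curve over $\CC(\PP^2)$ of height $n\ge1$ and rank $r$. For every irreducible component $C$ of its discriminant curve,
$$
r\cdot\max\{\deg C^*,\,g(C)\}\le 10^9\,n\deg C .
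$$
\end{thm0}

Now let $D=\{F=0\}$ be a reduced plane curve of degree $d$, and let $V_D$ be a smooth projective model of $w^d=F$. For $\xi\ne1$, denote by $\mu(\xi)$ the multiplicity of $\xi$ as an eigenvalue of the covering transformation on $H^1(V_D,\CC)$. This is its multiplicity as a root of the Alexander polynomial of $D$ (cf.~\cite{Li}).

\begin{thm0}\label{alexander}
For every $\xi\neq1$ and every irreducible component $C$ of $D$,
$$
\mu(\xi)\cdot\max\{\deg C^*,\,g(C)\}\le 10^9\,d\deg C .
$$
\end{thm0}

Apart from the constant, Theorem~\ref{alexander} cannot be improved (Example~\ref{sharp}). Neither theorem involves the local types of the singularities, and together they give bounds that do not depend on the degree. Write $\gamma(D)$ for the sum of the geometric genera of the components of $D$, and $\kappa(D)$ for the number of its singular branches.

\begin{cor0}\label{uniform}
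Let $\varepsilon>0$.
\begin{enumerate}
\item If, in Theorem~{\rm\ref{threefold}}, the reduced discriminant $D$ satisfies $\max\{\gamma(D),\kappa(D)\}\ge\varepsilon n^2$, then $r\le 3\cdot10^{10}/\varepsilon$.
\item If a reduced curve $D$ of degree $d$ satisfies $\max\{\gamma(D),\kappa(D)\}\ge\varepsilon d^2$, then $\mu(\xi)\le 3\cdot10^{9}/\varepsilon$ for all $\xi\ne1$.
\end{enumerate}
\end{cor0}

These results fall short of a full answer to the question raised above. We do not prove that the differential equation comes from a pencil. Theorem~\ref{motion} also says nothing about a curve defined over $\CC(t)$, for which one can take $Q=v$.

All three theorems follow from one statement about multivalued functions. We apply it to the elliptic logarithms of the sections of $E$, and to the coordinates of the Albanese map of $V_D$. The terms used are defined in Section~\ref{prelim}.

\begin{thm0}\label{main}
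Let $\Wc$ be an admissible system of degree $n$ and rank $N\ge 2\cdot10^4$, with singular curve $D$. Then $D$ is tangent to a non-zero symmetric differential of order at most $23$ and degree at most $10^7n/N$.
\end{thm0}

The idea of differentiating elliptic logarithms is Manin's \cite{Ma}. The osculating filtration and its fundamental forms are classical (cf.~\cite{GH}), and our computation of degrees is a two-dimensional version of the Pl\"ucker formulas. Wronskians were used to detect the invariant curves of a given vector field in \cite{Pe}; here they produce the differential equation itself.

Section~\ref{prelim} constructs the two admissible systems. The proofs occupy Section~\ref{proofs}, and Section~\ref{examples} contains examples. No attempt is made to optimize the constants.

\numberwithin{equation}{section}

\section{Preliminaries}\label{prelim}

\subsection{Symmetric differentials}

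We work in the analytic category. The surface $X$ is either $\PP^2$ or $\DD\times\PP^1$, where $\DD$ is a disk, and $\ell$ is a general line or a general fiber $\{s\}\times\PP^1$. The \emph{degree} of a divisor or of a coherent sheaf is its degree on $\ell$. The bundle $T_X|_\ell$ is a sum of line bundles of non-negative degree. A \emph{general} point of a curve is a point outside a discrete subset.

A \emph{symmetric differential} of order $h$ and degree $m$ is a section $\sigma$ of $\Sym^h\Omega^1_X\otimes M$, where $M$ is a line bundle of degree $m$. Restriction to $\ell$ shows that $m\ge0$ if $\sigma\ne0$. A reduced curve is \emph{tangent} to $\sigma$ if the pull-back of $\sigma$ to its smooth part is zero. This includes the case in which $\sigma$ vanishes along the curve.

\begin{lem}\label{class}
Let $C\subset\PP^2$ be an irreducible curve of degree $\delta$, tangent to a non-zero symmetric differential of order $h\le23$ and degree $m$. Then $\deg C^*\le m\delta$ and $g(C)\le 44\,m\delta$.
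\end{lem}

\begin{proof}
We may assume $\delta\ge2$. Let $\pi:\mathbb F\to\PP^2$ be the variety of pairs consisting of a point and a line through it. The differential defines a divisor of bidegree $(m-2h,h)$ on $\mathbb F$ that contains the conormal curve $\widetilde C$. Let $\Sigma=\{S=0\}$ be a reduced irreducible component containing $\widetilde C$, of bidegree $(a,b)$. Then $a+b\le m$ and $b\le23$. If $b=0$, then $\delta\le m$ and both inequalities are clear. So let $b\ge1$; then $\Sigma\not\supset\pi^{-1}(C)$.

For a general point $O$, the curve $S(x,x\wedge O)=0$ has degree $a+b$ and does not contain $C$. It passes through the $\deg C^*$ points of $C$ whose tangent contains $O$. Hence $\deg C^*\le m\delta$.

The contact distribution $\mathcal D\subset T_{\mathbb F}$ has rank $2$ and determinant $\Oc(1,1)$. Along $\Sigma$, the restriction of $dS$ to $\mathcal D$ is therefore a section of $\mathcal D\otimes\Oc(a-1,b-1)$. It is tangent to $\widetilde C$, because the tangent lines of $\widetilde C$ lie in $\mathcal D\cap\ker dS$.

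Suppose that this section is not identically zero on $\widetilde C$. It lifts holomorphically to the normalization, since local flows do, and so
$$
2g(C)-2\le(a-1)\delta+(b-1)\deg C^*\le 23\,m\delta .
$$
Otherwise the derivative of $S$ along the fibers of $\pi$ vanishes on $\widetilde C$. Then $b\ge2$, and $C$ lies in the discriminant curve of $\Sigma\to\PP^2$, which has degree $(b-1)(2a+b)\le44m$. In this case $2g(C)-2\le\delta^2\le44\,m\delta$. The bound on $g(C)$ follows in both cases.
\end{proof}

\subsection{Admissible systems}

Let $D\subset X$ be a reduced curve with finitely many components $D_i$, all of positive degree. When $X=\DD\times\PP^1$ we assume that $D$ is smooth. Put $U=X\setminus D$, and let $L$ be a line bundle on $X$ of degree $n\ge1$.

\begin{defn}\label{admissible}
An \emph{admissible system} of degree $n$ with singular curve $D$ is a locally constant subsheaf $\Wc\subset L^{-1}|_U$ of finite dimensional vector spaces, together with an irreducible local subsystem $\Pc$, subject to the following conditions.
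\begin{enumerate}
\item[(a)] The quotient $\Wc/\Pc$ is trivial. The local sections of $\Pc$ have no common zero. Either $\Pc$ has rank one and finite monodromy, or it has rank two and trivial determinant.
\item[(b)] Near a general point of $D_i=\{f=0\}$, the eigenvalues of the local monodromy $T_i$ are roots of unity and $\Wc=\Wc^{T_i}+\Pc$. On sectors, all sections of $\Wc$ are $O(|f|^{-a})$ for some $a<1$, and some section is unbounded.
\item[(c)] $\sum_i\rk(T_i-1)\deg D_i\le 12n$.
\end{enumerate}
\end{defn}

Condition (b) implies $\rk(T_i-1)\le2$. We shall use the following observation twice.
\begin{equation}\label{liouville}
\parbox{0.8\textwidth}{A single-valued holomorphic section of $L^{-1}|_U$ with the growth allowed in (b) is zero.}
\end{equation}
Indeed, such a section extends to $X$, and $L^{-1}$ has negative degree on curves that cover $X$.

\begin{lem}\label{socle}
Every non-zero local subsystem of $\Wc$ contains $\Pc$.
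\end{lem}

\begin{proof}
A subsystem that does not contain $\Pc$ meets it in zero. It then embeds in $\Wc/\Pc$, so it is trivial, and it vanishes by \eqref{liouville}.
\end{proof}

\subsection{Elliptic logarithms}

Let $E$ be as in Theorem~\ref{threefold}, with $X=\PP^2$, or as in Theorem~\ref{motion}, with $X=\DD\times\PP^1$. In the second case, a minimal equation, the bad places and a finite set of generators of $E(\Bbbk(t))$ are defined over the function field of a curve. We take for $\DD$ a small disk with coordinate $s$ about a general point of that curve, so that the bad places become disjoint graphs.

In both cases we have a minimal equation $y^2=x^3+Ax+B$ with $A\in H^0(L^4)$ and $B\in H^0(L^6)$, where $\deg L=n$. Let $D$ be the reduced zero set of $\Delta=4A^3+27B^2$. The periods of $dx/y$ form a local system of lattices $\Lambda\subset L^{-1}|_U$. Every point $P$ of the Mordell--Weil group $\mathrm{MW}$ extends to a section over $U$, and has a logarithm
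$$
z_P=\int_O^P\frac{dx}y ,
$$
which is a local section of $L^{-1}$ defined modulo $\Lambda$. Let $\Pc$ be the complex span of $\Lambda$, and let $\Wc$ be the span of $\Pc$ and the $z_P$.

\begin{lem}\label{elliptic}
The system $\Wc$ is admissible of degree $n$. Its rank is at least $r$ if $j$ is not constant, and at least $r/2$ if $j$ is constant.
\end{lem}

\begin{proof}
The quotient $\Wc/\Pc$ is trivial, and the periods have no common zero. If $j$ is not constant, then it is not constant on $\ell$, and the monodromy of $\Lambda$ has finite index in $\mathrm{SL}_2(\ZZ)$. Thus $\Pc=\Lambda\otimes\CC$ is irreducible with trivial determinant. If $j$ is constant, then $\Pc=\Lambda\otimes\RR$ has complex rank one and finite monodromy. This is (a).

For (b) we use the description of singular fibers (\cite{Ko}, \cite[IV.9]{Si}). At the generic point of $D_i$, the points with non-singular reduction form a subgroup of finite index. Near a general point of $D_i$, a multiple of $P$ is therefore a section of the smooth locus of the Weierstrass model. The relative exponential map from $L^{-1}$ onto this locus is a local isomorphism, so that multiple has a holomorphic single-valued logarithm. Hence $\Wc=\Wc^{T_i}+\Pc$, and only the growth of the periods remains to be checked. The local monodromy is quasi-unipotent. On sectors, the largest period in a basis is comparable to $|f|^{-\alpha}\,|\log f|^{\beta}$, where
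$$
12\alpha=\operatorname{ord}_f\Delta-\max\{0,-\operatorname{ord}_fj\}\in[0,10],
$$
and $\beta$ is $1$ if $j$ has a pole along $D_i$ and $0$ otherwise. Since $\alpha$ and $\beta$ are not both zero, (b) holds.

Next, $\rk(T_i-1)=1$ for multiplicative reduction, while $\rk(T_i-1)\le2\le\operatorname{ord}_f\Delta$ for additive reduction. As $\deg\Delta=12n$, we obtain (c).

Finally, the monodromy of $z_P$ defines a homomorphism $\mathrm{MW}\otimes\QQ\to H^1(U,\Lambda\otimes\QQ)$. If $P$ is in its kernel, a multiple of $P$ has a single-valued logarithm, which vanishes by \eqref{liouville}. So this homomorphism is injective. It follows that $\mathrm{MW}\otimes\CC$ in the first case, and $\mathrm{MW}\otimes\RR$ in the second, injects into $H^1(U,\Pc)$. These injections factor through $\Wc/\Pc$.
\end{proof}

\subsection{Albanese coordinates}

Let $D=\{F=0\}\subset\PP^2$ be reduced of degree~$d$.

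\begin{lem}\label{albanese}
If $\xi\ne1$ and $\mu(\xi)>0$, there is an admissible system with singular curve $D$, of degree less than $d$ and rank at least $\mu(\xi)/2$.
\end{lem}

\begin{proof}
Galois conjugate eigenvalues have equal multiplicities, and every root of unity other than $1$ has a conjugate with argument in $[\pi/3,5\pi/3]$. By Hodge symmetry there is an integer $n\in[d/6,5d/6]$ such that the space $H$ of holomorphic $1$-forms on $V_D$ transforming like $w^n$ has dimension at least $\mu(\xi)/2$.

Regard a branch of $w$ as a local section of $\Oc(1)$ on $U$. Put $L=\Oc(n)$ and
$$
\Wc=\{z/w^n: dz\in H\},\qquad \Pc=\CC\,w^{-n}.
$$
These sheaves do not depend on the branch, and $\Wc/\Pc$ is the trivial system with fiber $H$. Near a smooth point of $D$, the cover has coordinates $(w,x)$. The primitive $z$ that vanishes at the origin transforms like $w^n$, so $z/w^n$ is a holomorphic function of $(w^d,x)$. Since $|w^{-n}|=|F|^{-n/d}$, conditions (a) and (b) hold. Condition (c) follows from $d\le 6n$.
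\end{proof}

\section{Proof of Theorems \ref{motion}, \ref{threefold}, \ref{alexander} and \ref{main}}\label{proofs}

Fix an admissible system $\Wc$ of degree $n$ and rank $N$.

\subsection{The osculating filtration}

Let $\Vc$ be Deligne's extension \cite[II.5]{De} of the flat bundle $\Wc^\vee\otimes\Oc_U$, with the eigenvalues of the residues in $[0,1)$. At singular points of $D$ we construct it on an embedded resolution and take the double dual of the direct image. Thus $\Vc$ is a vector bundle on $X$. Evaluation of sections of $\Wc$ defines a map $e:L|_U\to\Vc|_U$.

Near a general point of $D_i$, choose coordinates $(f,x)$ with $D_i=\{f=0\}$, trivialize $L$, and let $V$ be a stalk of $\Wc^\vee$. The sections of $\Vc$ are the multivalued functions $f^\rho v$, where $v$ is a holomorphic function with values in $V$. Here $\rho$ is a constant endomorphism with eigenvalues in $[0,1)$. In terms of $v$, the connection and its residue satisfy
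$$
\nabla=d+\rho\,\frac{df}f,\qquad \im\rho=(\Wc^{T_i})^\perp .
$$
In particular $\rk\rho=\rk(T_i-1)$, and by (b)
\begin{equation}\label{inject}
\im\rho\cap\Pc^\perp=0 .
\end{equation}

Write $e=f^\rho v$. By the growth condition, the component of $v$ in the generalized $0$-eigenspace of $\rho$ is holomorphic, and the other components have at most simple poles. Therefore
\begin{equation}\label{pole}
v\in\Oc\otimes V+f^{-1}\Oc\otimes\im\rho .
\end{equation}
Put $\tilde v=v$ if $v$ is holomorphic, and $\tilde v=fv$ otherwise. Then
\begin{equation}\label{nonzero}
\rho\,\tilde v|_{D_i}\not\equiv0 .
\end{equation}
Indeed, if $v$ has a pole, then $\tilde v|_{D_i}$ is non-zero and lies in the subspace on which $\rho$ is invertible. If $v$ is holomorphic and \eqref{nonzero} fails, then $e$ is bounded, contrary to (b).

Let $G_k\subset\Vc$ be the saturated subsheaf generically spanned by the covariant derivatives of $e$ of order at most $k$. Set
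$$
N_k=\rk G_k,\qquad d_k=\deg G_k,\qquad \gr_k=G_k/G_{k-1},\qquad h_k=\rk\gr_k .
$$
A holomorphic function is determined by its Taylor series, so there is a least $K$ with $G_K=\Vc$. Outside a discrete set, the $G_k$ are subbundles and $\nabla G_k\subset G_{k+1}\otimes\Omega^1_X(\log D)$. In particular, at a general point $p\in D_i$,
\begin{equation}\label{shift}
\rho\,G_k(p)\subset G_{k+1}(p).
\end{equation}

\begin{lem}\label{degrees}
We have $nN_k-12n(k+1)\le d_k\le n$. Consequently $N_k\le12k+13$.
\end{lem}

\begin{proof}
Outside a finite set there is an exact sequence
$$
0\to(\Wc/\Pc)^\vee\otimes\Oc\to\Vc\to\Hc\to0,
$$
where $\Hc$ extends $\Pc^\vee\otimes\Oc_U$ in the same way. The first term is trivial, so for the upper bound it suffices to show that all subsheaves of $\Hc$ have degree at most $n$. By the residue theorem, $\deg\Hc=-\sum_i\operatorname{tr}(\rho_i)\deg D_i\le0$, where $\rho_i$ is the residue along $D_i$. This settles the case of rank one.

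In rank two, let $D'$ be the union of the components along which $v$ has a pole. By (a), \eqref{inject} and \eqref{nonzero}, the image of $e$ saturates to a line subbundle $L(-D')$ of $\Hc$. Along a component of $D'$ the trace of $\rho$ is positive, and it is an integer because $\det\Pc$ is trivial. Hence $\deg\Hc\le-\deg D'$, and the quotient of $\Hc$ by $L(-D')$ has degree at most $-n$. The upper bound follows.

For the lower bound, restrict to $\ell$ the dual of the bundle of $k$-jets of $L^{-1}$ on $X$. It is a successive extension of the bundles $(\Sym^iT_X\otimes L)|_\ell$ for $i\le k$. So each of its quotients has degree at least $n$ times its rank. By \eqref{pole}, the derivatives of $e$ of order at most $k$ lie in $\Oc\otimes V+f^{-k-1}\Oc\otimes\im\rho$. They thus map the dual jet bundle into a bundle on $\ell$ that contains $\Vc|_\ell$, with colength at most $12n(k+1)$ by (c). The image has rank $N_k$ and degree at least $nN_k$. Its intersection with $\Vc|_\ell$ is a subsheaf of $G_k|_\ell$ of full rank.
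\end{proof}

\subsection{Fundamental forms}

The connection induces $\Oc$-linear maps
$$
\theta_k:\gr_k\to\gr_{k+1}\otimes\Omega^1_X(\log D).
$$
By flatness, for tangent vectors $\tau$ and $\tau'$ we have
\begin{equation}\label{commute}
\theta_{k+1}(\tau)\,\theta_k(\tau')=\theta_{k+1}(\tau')\,\theta_k(\tau).
\end{equation}
At a sufficiently general point $p\in U$, the space $\bigoplus_k\gr_k(p)$ is thus a quotient $R/I$ of the polynomial ring in two variables $R=\Sym T_pX$.

By Lemma~\ref{degrees} we have $N_{23}\le289$, whereas $\dim R_{\le23}=300$. So $I$ contains a non-zero form of degree $23$. If the linear form $\tau$ does not divide it, then $R/(I,\tau)$ vanishes in degrees at least $23$. Hence $\theta_k(\tau)$ is surjective for $k\ge22$, and
\begin{equation}\label{decrease}
23\ge h_{22}\ge h_{23}\ge h_{24}\ge\cdots .
\end{equation}

Call $k\ge22$ \emph{stationary} if $h_k=h_{k+1}>0$. For such $k$, the determinant of $\theta_k$ is a non-zero meromorphic symmetric differential of order $h_k$, with values in $\det\gr_{k+1}\otimes(\det\gr_k)^{-1}$. Its pole order along $D_i$ is at most the rank $p_{k,i}$ of the residue of $\theta_k$, which is the map $\gr_k(p)\to\gr_{k+1}(p)$ induced by $\rho$. The images of these maps lie in the associated graded space of $\im\rho$. Therefore $\sum_kp_{k,i}\le\rk\rho$.

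Twisting by $\Oc(\sum_ip_{k,i}D_i)$ and extending across a discrete set, we turn $\det\theta_k$ into a non-zero holomorphic symmetric differential $\sigma_k$. Its degree is
\begin{equation}\label{plucker}
b_k=d_{k+1}-2d_k+d_{k-1}+p_k\ge0,
\end{equation}
where $p_k=\sum_ip_{k,i}\deg D_i$. By (c) we have $\sum_kp_k\le12n$.

\begin{lem}\label{tangent}
Suppose that $k$, $k+1$ and $k+2$ are stationary. Then every component $D_i$ is tangent to one of $\sigma_k,\sigma_{k+1},\sigma_{k+2}$.
\end{lem}

\begin{proof}
Note that $k+2<K$. We work near a general point of $D_i$, in the trivialization above.

\emph{Step 1. There is an eigenvector $c\in\im\rho$ of $\rho$ with $c\in G_2(p)$ for all nearby $p\in D_i$.} Put $I_l(p)=G_l(p)\cap\im\rho$. By \eqref{nonzero} and \eqref{shift} we have $I_1(p)\ne0$. If $I_2(p)=\im\rho$, any eigenvector in $\im\rho$ will do. Otherwise $I_1(p)=I_2(p)$ is a line, because $\rk\rho\le2$. Both $\rho$ and $\partial_x$ carry $I_1$ into $I_2$, so this line is an eigenline independent of $p$.

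Let $\rho c=\lambda c$, where $0\le\lambda<1$. As a constant section of $\Vc$, the vector $c$ satisfies $\nabla_xc=0$ and $f\nabla_fc=\lambda c$.

\emph{Step 2. For $l<K$, the section $c$ does not lie in $G_l$.} Otherwise the flat section $f^{-\lambda}c$ and all its analytic continuations would lie in $G_l$. Their common kernel is a local subsystem of $\Wc$, and by \eqref{inject} it does not contain $\Pc$. It is zero by Lemma~\ref{socle}, which forces $G_l=\Vc$.

For $l<K$, let $\nu_l$ be the order of vanishing along $D_i$ of the image of $c$ in $\Vc/G_l$. These orders are finite and non-decreasing, and $\nu_2\ge1$.

\emph{Step 3. We have $\nu_{k+2}>\nu_{k-1}$.} Put $\nu=\nu_{k-1}$, and write $c=c_0+f^\nu u$, with $c_0$ a section of $G_{k-1}$ and $u$ holomorphic. Applying $f\nabla_f-\lambda$ gives
$$
f^\nu(f\nabla_f+\nu-\lambda)u=-(f\nabla_f-\lambda)c_0\in G_k .
$$
Since $G_k$ is saturated, $(\rho+\nu-\lambda)u(p)\in G_k(p)$ for $p\in D_i$. The eigenvalues of $\rho+\nu-\lambda$ are positive. The minimal polynomial of $\rho$ has degree at most $1+\rk\rho\le3$, so the inverse of $\rho+\nu-\lambda$ is a polynomial in $\rho$ of degree at most $2$. By \eqref{shift}, $u(p)\in G_{k+2}(p)$ for all $p\in D_i$, which proves the claim.

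\emph{Step 4.} By Step 3 there is $l\in\{k,k+1,k+2\}$ with $\nu_l>\nu_{l-1}$. Write $c=c_0+f^{\nu_{l-1}}u$, now with $c_0$ a section of $G_{l-1}$. Then $u|_{D_i}$ is a section of $G_l|_{D_i}$ with non-zero image in $\gr_l|_{D_i}$. From $\nabla_xc=0$ we get
$$
f^{\nu_{l-1}}\nabla_xu=-\nabla_xc_0\in G_l ,
$$
so $\nabla_xu\in G_l$. Since $\nabla_x$ commutes with restriction to $D_i$, the class of $u|_{D_i}$ lies in the kernel of $\theta_l(\partial_x)|_{D_i}$. Hence $\det\theta_l(\partial_x)$ vanishes on $D_i$, and $D_i$ is tangent to $\sigma_l$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
By Lemma~\ref{degrees} we have $N\le12K+13$. As $N\ge2\cdot10^4$, it follows that $K\ge1665$ and $K\ge N/13$. Put $q=\lfloor(K-21)/138\rfloor$, so that $q\ge K/153$.

By \eqref{decrease}, the $K-21$ numbers $h_{22},\dots,h_K$ are non-increasing and lie between $1$ and $23$. They are therefore constant on $6q$ consecutive indices, say $a-3q+1,\dots,a+3q$. Every $k$ with $|k-a|<3q$ is stationary. Summing \eqref{plucker} with the weights $3q-|k-a|$ and using Lemma~\ref{degrees}, we obtain
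\begin{align*}
\sum_{|k-a|<3q}(3q-|k-a|)\,b_k&\le d_{a+3q}+d_{a-3q}-2d_a+36qn\\
&\le 2n+24n(a+1)+36qn\le24nK ,
\end{align*}
where the last step uses $a\le K-3q$.

Split $a,\dots,a+3q-1$ into $q$ consecutive triples. The smallest weights in these triples are $3q-2,3q-5,\dots,1$, and their sum is at least $q^2$. Since all $b_k$ are non-negative, some triple $k,k+1,k+2$ satisfies
$$
b_k+b_{k+1}+b_{k+2}\le\frac{24nK}{q^2}\le24\cdot153^2\cdot13\,\frac nN<10^7\,\frac nN .
$$

Taking determinants in \eqref{commute} shows that $\sigma_k,\sigma_{k+1},\sigma_{k+2}$ are proportional at a general point of $X$. Thus $\sigma_l=\phi_l\sigma$ for these three indices, where $\sigma$ is a symmetric differential with isolated zeros and the $\phi_l$ are holomorphic sections of line bundles. The differential $\phi_k\phi_{k+1}\phi_{k+2}\,\sigma$ has order $h_k\le23$ and degree
$$
b_k+b_{k+1}+b_{k+2}-2\deg\sigma\le10^7n/N .
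$$
It is a multiple of each $\sigma_l$. By Lemma~\ref{tangent}, all of $D$ is tangent to it.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{motion}}]
If $r<2\cdot10^4$, take $Q=\prod_i(t-t_i)$, which has degree at most $12n$. Otherwise, Lemma~\ref{elliptic} and Theorem~\ref{main} give a non-zero differential
$$
\sum_{l=0}^ha_l(s,t)\,dt^l\,ds^{h-l},\qquad h\le23,
$$
on $\DD\times\PP^1$, to which the graphs of the $t_i$ are tangent. Each $a_l$ is a polynomial in $t$ of degree at most $10^7n/r$, with coefficients holomorphic in $s$. Tangency means that $\sum_la_l(s,t_i)(t_i')^l=0$ for all $i$.

These are homogeneous linear equations for the coefficients of the $a_l$, and their entries are algebraic functions of $s$. They have a non-zero solution in the field of meromorphic functions on $\DD$, hence also in~$\Bbbk$.
\end{proof}

\begin{proof}[Proof of Theorems~{\rm\ref{threefold}} and~{\rm\ref{alexander}}]
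Both $\deg C^*$ and $g(C)$ are at most $(\deg C)^2$, and $\deg C$ is at most $12n$, respectively $d$. So we may assume that $r$, respectively $\mu(\xi)$, is at least $4\cdot10^4$. By Lemma~\ref{elliptic} or Lemma~\ref{albanese}, together with Theorem~\ref{main}, the curve $C$ is tangent to a non-zero symmetric differential of order at most $23$. Its degree is at most $2\cdot10^7n/r$, respectively $2\cdot10^7d/\mu(\xi)$. Now apply Lemma~\ref{class}.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{uniform}}]
Summing over the components of $D$ gives
$$
r\,\gamma(D)\le12\cdot10^9n^2,\qquad \mu(\xi)\,\gamma(D)\le10^9d^2 .
$$
A general projection to $\PP^1$ ramifies at every singular branch, so $\kappa(D)\le2\deg D+2\gamma(D)$ by the Riemann--Hurwitz formula. It remains to note that $r\le10n$ and $\mu(\xi)\le d$. For the first inequality, restrict $E$ to a very general line; the resulting elliptic surface has $h^{1,1}=10n$. For the second, $H^1(V_D,\CC)$ injects into the cohomology of the preimage of a general line, whose non-trivial eigenspaces have dimension $d-2$.
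\end{proof}

\section{Examples}\label{examples}

The first example shows that Theorem~\ref{alexander} has the right order of magnitude, however large the multiplicity is. The second shows that the hypothesis of Corollary~\ref{uniform} allows singular points whose multiplicity is proportional to the degree.

\begin{example}\label{sharp}
Let $F$ and $G$ be general forms of degree $\delta\ge2$, let $q\ge3$, and let $D=\{F^q+G^q=0\}$. Then $d=q\delta$, and the components $C$ of $D$ are smooth of class $\delta(\delta-1)$. The map $[F:G:w^\delta]$ sends $V_D$ equivariantly onto the Fermat curve of degree $q$. Hence $\mu(\xi)\ge q-2$ whenever $\xi^q=1$ and $\xi\ne1$, and
$$
\mu(\xi)\deg C^*\ge(q-2)\,\delta(\delta-1)\ge\tfrac16\,d\deg C .
$$
\end{example}

\begin{example}
Let $A$ and $B$ be general forms of degrees $8k$ and $12k$, with multiplicities $4k$ and $6k$ at a point $O$. The curve $y^2=x^3+Ax+B$ has height $n=2k$. Its discriminant has degree $24k$ and multiplicity $12k$ at $O$. It also has $96k^2-24k^2=18n^2$ ordinary cusps, at the other points where $A=B=0$.

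By Corollary~\ref{uniform}, the rank is at most $3\cdot10^{10}$ for every specialization of $A$ and $B$ that retains $n^2$ of these cusps. This holds for all $k$, whatever other singularities appear.
\end{example}

\begin{remark}
In Example~\ref{sharp}, and for families obtained by base change, the differential can be taken of order one and has a rational first integral. Our argument proves neither property in general. The gap cannot be closed by looking at the curve alone: any number of tangent lines to a conic are tangent to one fixed differential of order two. In particular, we leave open whether an elliptic curve over $\CC(\PP^2)$ of sufficiently large rank must descend to the function field of a curve.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CL} J.I.~Cogolludo-Agust\'in and A.~Libgober, \emph{Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. \textbf{697} (2014), 15--55.

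\bibitem{Cox} D.A.~Cox, \emph{Mordell--Weil groups of elliptic curves over $\CC(t)$ with $p_g=0$ or $1$}, Duke Math. J. \textbf{49} (1982), 677--689.

\bibitem{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{GH} P.~Griffiths and J.~Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 355--452.

\bibitem{HK} K.~Hulek and R.~Kloosterman, \emph{Calculating the Mordell--Weil rank of elliptic threefolds and the cohomology of singular hypersurfaces}, Ann. Inst. Fourier \textbf{61} (2011), 1133--1179.

\bibitem{Kl} R.~Kloosterman, \emph{Cuspidal plane curves, syzygies and a bound on the MW-rank}, J. Algebra \textbf{375} (2013), 216--234.

\bibitem{Ko} K.~Kodaira, \emph{On compact analytic surfaces II}, Ann. of Math. (2) \textbf{77} (1963), 563--626.

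\bibitem{Li} A.~Libgober, \emph{Alexander polynomial of plane algebraic curves and cyclic multiple planes}, Duke Math. J. \textbf{49} (1982), 833--851.

\bibitem{Ma} Yu.I.~Manin, \emph{Rational points of algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{27} (1963), 1395--1440.

\bibitem{Pe} J.V.~Pereira, \emph{Vector fields, invariant varieties and linear systems}, Ann. Inst. Fourier \textbf{51} (2001), 1385--1405.

\bibitem{SS} M.~Sch\"utt and T.~Shioda, \emph{Elliptic surfaces}, arXiv:0907.0298.

\bibitem{Si} J.H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Graduate Texts in Math. 151, Springer, 1994.

\bibitem{R76} \emph{An elliptic curve over $\CC(t)$ of Mordell--Weil rank $76$}, preprint, arXiv:2612.49086.

\end{thebibliography}

\end{document}
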